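\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Blow-up under the null condition]
{Blow-up of small solutions to systems of anisotropic wave equations
satisfying the null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35L52, 35B44; Secondary 35L71, 74E10}

\begin{abstract}
We show that the global existence theorem of Christodoulou and Klainerman
does not survive arbitrarily small, constant, symmetric perturbations of
the principal part. For a fixed system of three wave equations in three
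space dimensions, with only classical null forms as nonlinear terms, we find
an open set of strictly hyperbolic perturbations for which the least lifespan
for data of size $\ep$ has the exact order $(\ep^{-1}\log\ep^{-1})^6$.
Any parabolic point of the slowness surface can be used to produce blow-up.
For an open set of operators, which accumulates at every isotropic elastic
medium, small complex-valued solutions become arbitrarily large for generic
null forms, whatever the terms of higher order.

The proof combines a lower bound for free waves along a caustic ray with
geometric optics for the transposed equation. A wave of high frequency can
travel on this ray in a direction of oscillation on which the null form does
not vanish, and it is then amplified faster than any power of time.
\end{abstract}
\maketitle

\section{Introduction}
We study small solutions to the system
\begin{equation}\label{eq}
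Pu:=\partial_t^2u-A(\nabla)u=F(\partial u),\quad t>0,\ x\in\R^n,
\end{equation}
with data
\begin{equation}\label{data}
(u(0),\partial_tu(0))=d=(f,g)\in C_0^\infty(B)\times C_0^\infty(B).
\end{equation}
Here $n\ge3$, the main case being $n=3$. The unknown $u$ has $m$ components,
$B$ is the unit ball, and
$\partial=(\partial_0,\dots,\partial_n)=(\partial_t,\nabla)$.
The symbol $A(\xi)$ is a real symmetric $m\times m$ matrix of quadratic
forms, positive definite for $\xi\ne0$. We write ${\mathcal P}_m$ for the set
of these operators $P$, with the topology of the coefficients. The map $F$ is
a real polynomial without constant or linear terms. Repeated Greek indices
are summed from $0$ to $n$. Solutions are real unless otherwise stated.

We say that \eqref{eq} satisfies the {\it null condition} if the quadratic
part of $F$ vanishes on every plane wave solution of $Pu=0$ (cf.\ \cite{HJ}).
The forms
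$$
Q_{\alpha\beta}(u_j,u_k)
=\partial_\alpha u_j\,\partial_\beta u_k-\partial_\beta u_j\,\partial_\alpha u_k
$$
vanish on all plane waves, so they are admissible for every $P$.

Consider first the case where $P$ is $\Box=\partial_t^2-\Delta$ in each
component. Small solutions are then global if $n\ge4$ \cite{K85}. If $n=3$,
they can blow up \cite{John}, but only after an exponentially long time
\cite{JK}, and Christodoulou \cite{Ch} and Klainerman \cite{K86} proved that
they are global under the null condition. This theorem was extended to
diagonal systems of operators $\Box_c=\partial_t^2-c^2\Delta$ by Yokoyama
\cite{Y} and Sideris and Tu \cite{ST}, and to isotropic elasticity by Agemi
\cite{Ag} and Sideris \cite{Si}. Much of the later work aims at weakening the
null condition; see Lindblad and Rodnianski \cite{LR} and, for two speeds,
Pusateri and Shatah \cite{PS} and Hidano, Yokoyama and Zha \cite{HYZ}. The
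last paper, which asks how far the structural assumptions can be relaxed, was
the starting point of the present one. A common principle lies behind these
results: the dangerous interactions are those between parallel waves of the
same speed.

Much less is known without rotational symmetry. The question of global
existence or blow-up for anisotropic systems goes back to John and Klainerman;
see the account in \cite{W}. Liess \cite{L} proved decay estimates for crystal
optics. Global existence for diagonal systems with different ellipsoidal cones
was obtained by Anderson \cite{An} and Klainerman and Wang \cite{KW} for cubic
terms, and by Wang \cite{W} for certain quadratic terms with a null structure.
To our knowledge, it has not been decided whether the null condition is
sufficient for general $P$, even for strictly hyperbolic $P$ close to $\Box$.
We prove that it is not, and that almost global existence fails as well.

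Let $\|d\|_s$ be the largest supremum norm of the derivatives of order $\le s$
of the components of $d$. Let $T(d)$ be the lifespan of the smooth solution,
and put
$$
T_s(\ep):=\inf\{T(d):\|d\|_s\le\ep\}.
$$
We call $P$ strictly hyperbolic if $A(\xi)$ has simple eigenvalues for all
$\xi\ne0$. Our first result concerns the system
\begin{equation}\label{model}
\begin{cases}
P(u_1,u_2)=0,\\
\Box u_3=(\partial_tu_3)^2-|\nabla u_3|^2+Q_{13}(u_1,u_3),
\end{cases}
\end{equation}
whose small solutions are global when $P=\Box I_2$.

\begin{theorem}\label{thm1}
Let $n=3$. There is an open set ${\mathcal U}\subset{\mathcal P}_2$, with
$\Box I_2$ in its closure, such that the following holds for
$P\in{\mathcal U}$. The principal part $P\oplus\Box$ of \eqref{model} is
strictly hyperbolic, and for every $s\ge5$ there is $C>0$ such that
$$
C^{-1}(\ep^{-1}\log\ep^{-1})^6\le T_s(\ep)\le C(\ep^{-1}\log\ep^{-1})^6
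$$
for all small $\ep>0$. If $T(d)<\infty$, then $\max_xu_3(t,x)\to\infty$ as
$t\to T(d)$.
\end{theorem}

To describe the cause, we need some terminology. Let $\xi\ne0$, and let
$\lambda(\xi)^2$, $\lambda(\xi)>0$, be a simple eigenvalue of $A(\xi)$ with
real unit eigenvector $r$. Then $\lambda$ extends to a smooth function near
$\xi$, homogeneous of degree one. With the group velocity
$v=\nabla\lambda(\xi)$, we call $(\xi,r,v)$ a {\it mode} of $P$. Note that
$\lambda(\xi)=v\cdot\xi$ and $\nabla^2\lambda(\xi)\xi=0$. For $n=3$ the mode
is {\it parabolic} if $\nabla^2\lambda(\xi)$ has rank at most one, that is, if
the slowness surface $\{\lambda=1\}$ has zero Gaussian curvature at
$\xi/\lambda(\xi)$. For any $n$, the mode {\it focuses with order}
$\gamma\in(0,1)$ if for every small neighborhood $U$ of $\xi$ there is $c_U>0$
such that
\begin{equation}\label{focus}
\bigl|\{\zeta\in U:|\lambda(\zeta)-v\cdot\zeta|\le h\}\bigr|
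\ge c_Uh^{1-\gamma},\quad 0<h\le1.
\end{equation}
Every parabolic mode focuses with order $1/6$ (Lemma \ref{parabolic}).

Given $P\in{\mathcal P}_m$ and
$\tilde P=\partial_t^2-\tilde A(\nabla)\in{\mathcal P}_{\tilde m}$, we consider
two systems satisfying the null condition. The first requires $\tilde m=1$:
\begin{equation}\label{A}
P\phi=0,\quad
\tilde Pw=(\partial_tw)^2-\tilde A(\nabla w)+Q_{jk}(\phi_l,w).
\end{equation}
The second allows any $\tilde P$, in particular $\tilde P=P$:
\begin{equation}\label{B}
P\phi=0,\quad \tilde Pz=Q_{jk}(\phi_l,z),\quad
\tilde Pw=(|\partial z|^4+|\partial w|^4)e_1.
\end{equation}
Here $1\le j,k\le n$, $1\le l\le m$, and $e_1,e_2,\dots$ is the standard basis.

\begin{theorem}\label{thm2}
Let $(\xi,r,v)$ be a mode of $P$ which focuses with order $\gamma$, and let
$(\eta,\tilde r,v)$ be a mode of $\tilde P$ with the same group velocity.
Suppose
\begin{equation}\label{coupling}
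r_l(\xi_j\eta_k-\xi_k\eta_j)\ne0.
\end{equation}

{\rm(i)} For both \eqref{A} and \eqref{B}, and for every $s$, we have
$$
T_s(\ep)\le C_s(\ep^{-1}\log\ep^{-1})^{1/\gamma},\quad 0<\ep\le1/2.
$$

{\rm(ii)} Add to \eqref{A} a second scalar unknown, which obeys the equation
for $w$ with the sign of $Q_{jk}$ reversed. Then the data with $T(d)<\infty$
contain an open dense subset of all data \eqref{data}, in each norm
$\|\cdot\|_s$ with $s\ge n+2$.
\end{theorem}

Nothing is assumed here about the other characteristics, which may be
multiple. For the systems \eqref{A}, curvature is the exact dividing line.

\begin{theorem}\label{thm3}
Let $n=3$ and let $P\in{\mathcal P}_m$ be strictly hyperbolic. The following
are equivalent.

{\rm(a)} $P$ has no parabolic mode.

{\rm(b)} For all $\tilde P\in{\mathcal P}_1$ and all $j,k,l$, there are $s$
and $\ep>0$ such that $T_s(\ep)=\infty$ for \eqref{A}.
\end{theorem}

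The triangular form of \eqref{A} and \eqref{B} is not the source of the
instability. For complex-valued solutions, to which the results of
\cite{Ch}, \cite{K86} also apply, one nonzero coefficient is enough.

\begin{theorem}\label{thm4}
Let $(\xi,r,v)$ and $(\eta,\tilde r,v)$ be modes of $P\in{\mathcal P}_m$, the
first of which focuses with order $\gamma$. Put $X=(-v\cdot\xi,\xi)$ and
$Y=(-v\cdot\eta,\eta)$, and suppose
\begin{equation}\label{second}
\tilde r\cdot F''(0)[X\otimes r,\,Y\otimes\tilde r]\ne0.
\end{equation}
Let $s$, $K$, $\nu>0$ be arbitrary. For every sufficiently small $\ep>0$ there
are complex-valued data with $\|d\|_s\le\ep$ such that the solution to
\eqref{eq} satisfies
$$
\|\partial u(t)\|_{L^\infty}>\ep^{-K}
\quad\mbox{for some }t\le\ep^{-(1/\gamma)-\nu}.
$$
\end{theorem}

For $n=3$, call $P$ {\it resonant} if it has a parabolic mode $(\xi,r,v)$ and
a mode $(\eta,\tilde r,v)$ with $\xi\nparallel\eta$ and
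$r\nparallel\tilde r$. Typically this means that a cuspidal edge of the wave
front meets another sheet of the front. For such $P$ choose vectors
$a,\tilde a$ dual to $r,\tilde r$. The left-hand side of \eqref{second} equals
$\xi_j\eta_k-\xi_k\eta_j$ for $F=Q_{jk}(a\cdot u,\tilde a\cdot u)\tilde r$.
Hence \eqref{second} holds for all quadratic parts satisfying the null
condition, except those in a hyperplane.

By an elastic operator we mean $P\in{\mathcal P}_3$ with
$u\cdot A(\xi)u=W(E)$, where $E=(u\otimes\xi+\xi\otimes u)/2$ and the stiffness
$W$ is a positive definite quadratic form on symmetric matrices.

\begin{theorem}\label{thm5}
Let $n=3$.

{\rm(i)} Every operator ${\rm diag}(\Box_{c_1},\dots,\Box_{c_m})$ with two
equal speeds lies in the closure of an open subset of ${\mathcal P}_m$
consisting of resonant operators.

{\rm(ii)} Every isotropic stiffness lies in the closure of an open set of
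stiffnesses whose elastic operators are resonant.
\end{theorem}

Part (i) includes the operator ${\rm diag}(\Box,\Box,\Box_{c_0})$ of
\cite{HYZ}.

\begin{remark}\label{explicit}
Here are explicit examples. For $n=3$ and any $\delta>0$, let the first line
of \eqref{model} be
\begin{align*}
\Box u_1&=\delta^2\partial_3^2u_1
+2\delta\partial_3(\partial_1u_1+\partial_2u_2),\\
\Box u_2&=\delta^2\partial_3^2u_2
+2\delta\partial_3(\partial_2u_1-\partial_1u_2).
\end{align*}
Write $\xi'=\xi-\xi_ne_n$. The eigenvalues of the symbol are
\begin{equation}\label{ring}
\xi_n^2+(|\xi'|\pm\delta\xi_n)^2.
\end{equation}
Thus $(e_3-\delta e_1,e_1,e_3)$ is a mode which focuses with order $1/2$, and
Theorem \ref{thm2} with $\eta=e_3$ gives
$T_s(\ep)\le C(\ep^{-1}\log\ep^{-1})^2$.

For any $n\ge3$, the $n\times n$ symbol
$$
(|\xi|^2+\delta^2\xi_n^2)I+2\delta\xi_n(e_n\otimes\xi'+\xi'\otimes e_n)
$$
has the eigenvalues \eqref{ring} and $|\xi|^2+\delta^2\xi_n^2$. Its mode
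$(e_n+\delta e_1,(e_1-e_n)/\sqrt2,e_n)$ gives the same bound for \eqref{A}
with $\tilde P=\Box$ and $Q_{1n}(\phi_1,w)$. So the theorem of \cite{K85} for
$n\ge4$ is also destroyed by arbitrarily small perturbations, even under the
null condition.
\end{remark}

\begin{remark}
Several questions remain open. We do not know whether Theorem \ref{thm4} holds
for real solutions of an arbitrary system satisfying \eqref{second}, or whether
its solutions go on to blow up. The existence half of Theorem \ref{thm3} is
proved only for \eqref{A}. Finally, our mechanism increases the energy, and we
make no claim about energy-conserving equations such as those of
hyperelasticity.
\end{remark}

Let us explain the idea. Along the ray $x=tv$ of a parabolic mode, a free wave
of size $\ep$ can be as large as $\ep t^{-5/6}$. A second wave of frequency
$N\eta$, $N\gg1$, stays on this ray because it has the same group velocity.
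Since $\eta$ is not parallel to $\xi$, the null form does not weaken the
interaction, and the second wave is multiplied by about $\exp(c\ep t^{1/6})$.
This eventually outweighs the factor $N^{-s}$ imposed by the smoothness of the
data. For round cones, equal group velocities force parallel frequencies, which
is why the effect is absent from the classical theory.

The closest earlier work is that of Anderson and Zbarsky \cite{AZ}. They showed
by geometric optics that plane waves of null-form systems with $P=\Box$ can be
unstable, and they obtained blow-up in a special case. There the amplifier is
a non-decaying solution of infinite energy. Here it is produced by small,
compactly supported data. We also use Nirenberg's exponential substitution
(see \cite{K80}), Lax's construction of oscillatory solutions \cite{Lax}, and
the test function method \cite{MP}.

Two devices keep the argument free of assumptions on the rest of the slowness
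surface. We choose the free wave so that the amplification rate is a positive
definite function, and hence different sheets cannot cancel. We also apply
geometric optics to the transposed equation, so that its error is tested
against the solution assumed to exist. An energy estimate for the error would
be too crude, since stronger caustics may be present elsewhere.

Section \ref{prelim} contains three lemmas. The lower bound along a ray and the
amplification estimate are proved in Sections \ref{secray} and \ref{secamp}.
In Section \ref{secop} we construct the operators. Sections \ref{sec123} and
\ref{sec45} complete the proofs of the theorems.

\section{Preliminaries}\label{prelim}
We use the standard theory of symmetric hyperbolic systems without comment:
energy estimates, uniqueness, finite speed of propagation, smooth dependence
on parameters, and continuation as long as $\|\partial u\|_{L^\infty}$ is
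bounded. In particular, all solutions are supported in $|x|\le1+Ct$. A
{\it free wave} is a solution of $P\phi=0$ with data as in \eqref{data}. By
conservation of energy and the Sobolev inequality, each derivative of
$\partial\phi$ is bounded on $[0,\infty)\times\R^n$.

\begin{lemma}\label{parabolic}
For $n=3$, a parabolic mode focuses with order $1/6$.
\end{lemma}

\begin{proof}
Take a basis $\xi,\omega_1,\omega_2$ with $\nabla^2\lambda(\xi)\omega_1=0$. For
$\zeta=\rho(\xi+p_1\omega_1+p_2\omega_2)$ near $\xi$, homogeneity and Taylor's
formula give $|\lambda(\zeta)-v\cdot\zeta|\le C(p_2^2+|p|^3)$. The set in
\eqref{focus} therefore contains all points with $|\rho-1|\le c$,
$|p_1|\le ch^{1/3}$ and $|p_2|\le ch^{1/2}$.
\end{proof}

The next lemma is needed only for the existence statements. We say that a
strictly hyperbolic operator {\it has only folds} if for no branch $\lambda$
there are linearly independent $\xi,\omega$ with
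\begin{equation}\label{fold}
\nabla^2\lambda(\xi)\omega=0,\quad
\nabla^3\lambda(\xi)[\omega,\omega,\omega]=0.
\end{equation}
By homogeneity, \eqref{fold} is unchanged when a multiple of $\xi$ is added to
$\omega$. We may thus take $\xi,\omega$ orthonormal, so having only folds is an
open condition. It implies $\nabla^2\lambda\ne0$, because a cubic form on a
plane has a nontrivial zero.

\begin{lemma}\label{decay}
Let $n=3$ and let $P$ be strictly hyperbolic. A free wave with data $d$
satisfies
$$
\|\nabla\phi(t)\|_{W^{\ell,\infty}}\le C(1+t)^{-\sigma}\|d\|_{\ell+4},
$$
with $\sigma=5/6$ if $P$ has only folds, and with $\sigma=1$ if $P$ has no
parabolic mode.
\end{lemma}

\begin{proof}
For $t\le1$ use the energy estimate. For $t\ge1$ we first show that
\begin{equation}\label{osc}
\sup_y\Bigl|\int e^{it(y\cdot\zeta-\lambda(\zeta))}a(\zeta)d\zeta\Bigr|
\le Ct^{-\sigma},\quad a\in C_0^\infty(\R^3\setminus\{0\}).
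\end{equation}
By integration by parts and compactness, it suffices to consider $(y,\zeta)$
near a point $(\nabla\lambda(\xi),\xi)$. Write
$\zeta=\rho(\xi+p_1\omega_1+p_2\omega_2)$, where $\omega_1,\omega_2\perp\xi$
are orthonormal eigenvectors of $\nabla^2\lambda(\xi)$. The phase becomes
$t\rho\Psi(y,p)$. If the mode is not parabolic, stationary phase in $p$ gives
$t^{-1}$. At a fold we may assume $\partial_{p_2}^2\Psi\ne0$,
$\partial_{p_1}\partial_{p_2}\Psi=0$ and $\partial_{p_1}^3\Psi\ne0$ at the base
point. Stationary phase in $p_2$ leaves, up to $O(t^{-3/2})$, the factor
$t^{-1/2}$ times an integral in $p_1$ whose phase has nonzero third derivative.
Van der Corput's lemma \cite[Chapter VIII]{St} bounds that integral by
$Ct^{-1/3}$, and \eqref{osc} follows.

Now $\nabla\phi$ is obtained from $(\nabla f,g)$ by multipliers
$e^{\pm it\lambda}$ times smooth symbols of degree zero. By \eqref{osc} and
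scaling, the part with frequencies of size $2^j$ has $L^1$--$L^\infty$ norm at
most $C2^{j(3-\sigma)}t^{-\sigma}$. Summing in $j$, we bound
$\|\nabla\phi(t)\|_{L^\infty}$ by $Ct^{-\sigma}\|(\nabla f,g)\|_{W^{3,1}}$.
The same applies to the derivatives of $\phi$.
\end{proof}

The second equation of \eqref{A} reduces to the linear equation
\begin{equation}\label{linear}
\tilde Pz=Q_{jk}(\phi_l,z).
\end{equation}

\begin{lemma}\label{nirenberg}
Let $(f,g)$ be the data of $w$ in \eqref{A}, and let $z$ be the global solution
of \eqref{linear} with data $(1-e^{-f},e^{-f}g)$. Then $T(d)$ is the first time
at which $\max_xz=1$, or $\infty$ if there is none, and $w=-\log(1-z)$ before
that time. Moreover,
\begin{equation}\label{L1}
\|z(t)\|_{L^1}\le C(1+t)^n\quad\mbox{whenever }\max_xz(t,x)\le1,
\end{equation}
uniformly for bounded $\|(f,g)\|_0$.
\end{lemma}

\begin{proof}
For $z=1-e^{-w}$ we have $\partial z=e^{-w}\partial w$ and
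$$
\tilde Pz=e^{-w}\bigl(\tilde Pw-(\partial_tw)^2+\tilde A(\nabla w)\bigr).
$$
This gives the first assertion. Since $Q_{jk}$ is a spatial divergence,
$\int z\,dx$ is an affine function of $t$. Now use $|z|=2\max\{z,0\}-z$ and the
bound on the support.
\end{proof}

\section{Lower bound along a ray}\label{secray}
In this section we show that the integral of a free wave along a focusing ray
can be large.

\begin{proposition}\label{ray}
Let the mode $(\xi,r,v)$ of $P$ focus with order $\gamma$, and put
$X=(-v\cdot\xi,\xi)$. Let $b^0,\dots,b^n\in\R^m$ satisfy
$X_\alpha b^\alpha\cdot r\ne0$. Then there are a real free wave $\phi_*$ and
$c>0$ such that
\begin{equation}\label{raybound}
\max_{0\le t\le T}\int_0^tb^\alpha\cdot(\partial_\alpha\phi_*)(\tau,\tau v)d\tau
\ge cT^\gamma\quad\mbox{for all }T\ge1.
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi=\chi_0*\chi_0$, where $\chi_0\ge0$ is an even bump function with
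small support. Then $\chi\in C_0^\infty(B)$, $\hat\chi\ge0$ and
$\hat\chi(\xi)>0$. Let $\Phi$ be the matrix solution of $P\Phi=0$ with data
$(\chi I,0)$, and define
$$
\phi_*:=-(\partial_\beta\Phi)b^\beta.
$$
This is a real free wave. Write $A(\zeta)=\sum_j\lambda_j^2\,r_j\otimes r_j$
with measurable $\lambda_j(\zeta)>0$ and orthonormal $r_j(\zeta)$, and put
$X^{j,\pm}=(\pm\lambda_j,\zeta)$. Then
$$
b^\alpha\cdot(\partial_\alpha\phi_*)(t,tv)
=\frac1{2(2\pi)^n}\sum_{j,\pm}\int e^{it(v\cdot\zeta\pm\lambda_j)}
(X_\alpha^{j,\pm}b^\alpha\cdot r_j)^2\hat\chi(\zeta)d\zeta.
$$
The left-hand side is real, so it equals $\int\cos(tq)\,d{\mathfrak m}(q)$ for
a finite positive measure ${\mathfrak m}$ on $\R$. The weight belonging to the
given mode is bounded below near $\xi$. Hence \eqref{focus} gives
${\mathfrak m}([-h,h])\ge ch^{1-\gamma}$ for $0<h\le1$. If $G(t)$ denotes the
integral in \eqref{raybound}, we obtain
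$$
\frac1T\int_0^TG(t)dt=\int\frac{1-\cos(Tq)}{Tq^2}d{\mathfrak m}(q)
\ge\frac T4\,{\mathfrak m}\bigl([-T^{-1},T^{-1}]\bigr)\ge cT^\gamma,
$$
which implies \eqref{raybound}.
\end{proof}

\section{Amplification estimate}\label{secamp}
Let $(\eta,\tilde r,v)$ be a mode of $\tilde P\in{\mathcal P}_{\tilde m}$, and
put $Y=(-v\cdot\eta,\eta)$. We consider the linear problem
\begin{equation}\label{lin}
\tilde Pz=V^\alpha\partial_\alpha z,\quad z(0)=0,\quad\partial_tz(0)=h,
\end{equation}
with smooth complex matrices $V^\alpha(t,x)$. The dot product is extended
bilinearly to complex vectors. The {\it gain} along the ray is
\begin{equation}\label{gain}
\Gamma(t):=\frac1{2Y_0}\int_0^t
\tilde r\cdot Y_\alpha V^\alpha(\tau,\tau v)\tilde r\,d\tau.
\end{equation}
The result of this section says that a bound for $z$, even with a loss of $s$
derivatives, forces a logarithmic bound for the gain.

\begin{proposition}\label{amp}
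Given $s\in{\mathbb N}$ and $D\ge1$, there are $\ell\in{\mathbb N}$ and $C>0$
with the following property. Let $\Lambda\ge2$ and $0<T\le\Lambda$. Suppose
that the derivatives of $V^\alpha$ of order $\le\ell$ are bounded by $\Lambda$
on $[0,T]\times\R^n$, that
\begin{equation}\label{hyp1}
\int_0^T\!\!\int|z|\,dxdt\le\Lambda\|h\|_s
\quad\mbox{for all real }h\in C_0^\infty(B),
\end{equation}
and that
\begin{equation}\label{hyp2}
|\Gamma(t)|\le D\re\Gamma(T),\quad0\le t\le T.
\end{equation}
Then $\re\Gamma(T)\le C\log\Lambda$.
\end{proposition}

The proof occupies the two subsections below. Put
$\Gamma_*=\re\Gamma(T)\ge0$. We may assume $T>1/\Lambda$, since otherwise
$\Gamma_*\le C$. We fix
\begin{equation}\label{NJ}
N=\exp\frac{\Gamma_*}{s+2},\qquad\mbox{an integer }J\ge s+1+D(s+2).
\end{equation}
All constants depend only on $\tilde P$, the mode, $s$ and $D$.

\subsection{An approximate solution of the transposed equation}
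Set $\theta=Y_0t+\eta\cdot x$ and
$L\zeta=\tilde P\zeta+\partial_\alpha({}^tV^\alpha\zeta)$. For any amplitude
$a$,
$$
L(e^{-iN\theta}a)=e^{-iN\theta}\bigl((-iN)^2pa+(-iN)Ma+La\bigr),
$$
where
$$
p=Y_0^2I-\tilde A(\eta),\quad
M=2Y_0\partial_t-\sum_{j=1}^n(\partial_{\xi_j}\tilde A)(\eta)\partial_j
+Y_\alpha\,{}^tV^\alpha.
$$
The matrix $p$ annihilates $\tilde r$ and is invertible on $\tilde r^\perp$.
Differentiating the simple eigenvalue, we find
$\tilde r\cdot(\partial_{\xi_j}\tilde A)(\eta)\tilde r=-2Y_0v_j$. Hence, for a
scalar function $c$,
\begin{equation}\label{transport}
\tilde r\cdot M(c\tilde r)=2Y_0e^{-\Theta}(\partial_t+v\cdot\nabla)(e^\Theta c),
\end{equation}
where
$$
\Theta(t,x)=\frac1{2Y_0}\int_0^t
\tilde r\cdot Y_\alpha V^\alpha(\tau,x-(t-\tau)v)\tilde r\,d\tau.
$$

Fix a real $\psi\in C_0^\infty(B)$ with $\int\psi^2dx=1$. Starting from
$a_{-2}=a_{-1}=0$, we construct $a_j=c_j\tilde r+a_j^\perp$, with
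$\tilde r\cdot a_j^\perp=0$ and $0\le j\le J+1$, so that
\begin{equation}\label{recursion}
pa_j+Ma_{j-1}+La_{j-2}=0,\qquad\tilde r\cdot(Ma_j+La_{j-1})=0.
\end{equation}
The first equation determines $a_j^\perp$; it is solvable thanks to the second
equation for $j-1$. By \eqref{transport}, the second equation then determines
$c_j$ by integration along the lines $x=y+tv$. We take
$c_0(0,x)=\psi(\Lambda^2x)$ and $c_j(0,x)=0$ for $j\ge1$.

All $a_j$ are supported in the tube $|x-tv|\le\Lambda^{-2}$. The operators
$e^\Theta Me^{-\Theta}$ and $e^\Theta Le^{-\Theta}$ have coefficients which are
polynomials in derivatives of $V^\alpha$ and $\Theta$. Such derivatives are
$O(\Lambda^2)$ up to order $\ell$, and an integration in $t$ costs a factor
$T\le\Lambda$. By induction on $j$, the functions $e^\Theta a_j$ and their
derivatives of order $\le2(J+2-j)$ are therefore bounded by $\Lambda^C$,
provided $\ell$ is large in terms of $J$.

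Define $\zeta=e^{-iN\theta}\sum_{j=0}^{J+1}(-iN)^{-j}a_j$. By
\eqref{recursion},
$$
L\zeta=e^{-iN\theta}(-iN)^{-J}
\bigl(Ma_{J+1}+La_J+(-iN)^{-1}La_{J+1}\bigr).
$$
In the tube we have
$|\Theta(t,x)-\Gamma(t)|\le CT\Lambda\cdot\Lambda^{-2}\le C$. Also
$|\Gamma(t)-\Gamma(T)|\le C$ for $T-\Lambda^{-1}\le t\le T$. Together with
\eqref{hyp2}, this gives
\begin{align}
|L\zeta|&\le\Lambda^CN^{-J}e^{D\Gamma_*},&&0\le t\le T,\label{z1}\\
|\zeta|+|\partial_t\zeta|&\le\Lambda^CNe^{-\Gamma_*},
&&T-\Lambda^{-1}\le t\le T.\label{z2}
\end{align}

\subsection{Duality}
Take $h=e^{iN\eta\cdot x}\psi(\Lambda^2x)\tilde r$ in \eqref{lin}. Then
$$
\|h\|_s\le\Lambda^CN^s,\qquad\int h\cdot\zeta(0)\,dx=\Lambda^{-2n}.
$$
By linearity, \eqref{hyp1} holds for this complex $h$ with an extra factor $2$.
Let $\kappa(t)$ be a smooth cutoff which equals $1$ for $t\le T-\Lambda^{-1}$,
vanishes near $t=T$, and satisfies $|\kappa^{(j)}|\le C\Lambda^j$ for
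$j\le2$. Integration by parts in \eqref{lin} yields
$$
\int h\cdot\zeta(0)\,dx=\int_0^T\!\!\int z\cdot L(\kappa\zeta)\,dxdt.
$$
From \eqref{hyp1}, \eqref{z1}, \eqref{z2} and \eqref{NJ} we get
$$
1\le\Lambda^C\bigl(N^{s-J}e^{D\Gamma_*}+N^{s+1}e^{-\Gamma_*}\bigr)
\le2\Lambda^CN^{-1}.
$$
Thus $\Gamma_*=(s+2)\log N\le C\log\Lambda$, and Proposition \ref{amp} is
proved. \hfill$\Box$

\section{Operators with parabolic modes}\label{secop}
In this section $n=3$.

\subsection{Strictly hyperbolic operators near $\Box I_2$}

\begin{proposition}\label{setU}
There is an open set ${\mathcal U}\subset{\mathcal P}_2$, with $\Box I_2$ in
its closure, such that for $P\in{\mathcal U}$ the operator $P\oplus\Box$ is
strictly hyperbolic, $P$ has only folds, and $P$ has a parabolic mode
$(\xi,r,v)$ with $|v|=1$ and
\begin{equation}\label{c13}
r_1(\xi_1v_3-\xi_3v_1)\ne0.
\end{equation}
\end{proposition}

\begin{proof}
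Let $\kappa=2\cdot3^{-3/2}$, let $\delta>0$ be small, and put
$$
A(\xi)=|\xi|^2I+\begin{pmatrix}a&b\\b&-a\end{pmatrix},\quad
a=\delta(\xi_3^2-\xi_1^2-\xi_2^2),\quad b=\kappa\delta^2|\xi|^2.
$$
Let $\vartheta$ be the angle from $e_3$, let $\varphi$ be the azimuth, and let
a prime denote $d/d\vartheta$. On the unit sphere the eigenvalues are
$\lambda_\pm^2=1\pm G$, where
$$
G=\kappa\delta^2\langle y\rangle,\quad
y=\frac{\cos2\vartheta}{\kappa\delta},\quad\langle y\rangle=(1+y^2)^{1/2}.
$$
We have $G=O(\delta)$ and
$$
G'=-\frac{2\delta y}{\langle y\rangle}\sin2\vartheta,\qquad
G''=\frac{4(1-\kappa^2\delta^2y^2)}{\kappa\langle y\rangle^3}
-\frac{4\kappa\delta^2y^2}{\langle y\rangle}.
$$
For $\lambda=\lambda_\pm$, the eigenvalues of $\nabla^2\lambda$ in the
directions $e_\vartheta$ and $e_\varphi$ are, uniformly on the sphere,
\begin{align*}
R_1&=\lambda+\lambda''=1\pm3^{3/2}\langle y\rangle^{-3}+O(\delta),\\
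R_2&=\lambda+\lambda'\cot\vartheta=1+O(\delta).
\end{align*}
Since $G$, $(G')^2$ and $G''$ are smooth functions of $(y,\delta)$, so is
$R_1$. Hence parabolic modes occur only for $\lambda_-$, at
$y=\pm\sqrt2+O(\delta)$, and $R_1'\ne0$ there. The second derivative of
$p\mapsto\lambda(\xi+pe_\vartheta)$ is
$\langle p\rangle^{-3}R_1(\vartheta+\arctan p)$, so
$\nabla^3\lambda[e_\vartheta,e_\vartheta,e_\vartheta]=R_1'$. The operator thus
has only folds.

Fix one of the parabolic circles. On it we have
$v=\lambda\xi+\lambda'e_\vartheta$ with $\lambda'\ne0$, and $|v|$ is a constant
$c$ with
$$
c^2=1-\kappa\delta^2\langle y\rangle+\delta^2y^2\langle y\rangle^{-2}
+O(\delta^3)=1+O(\delta^3),
$$
by the choice of $\kappa$. As $G\ge\kappa\delta^2$, it follows that
$\lambda_-<c<\lambda_+$ on the whole unit sphere. Moreover $r_1\ne0$ because
$b\ne0$, and $\xi_1v_3-\xi_3v_1=-\lambda'\cos\varphi$. So \eqref{c13} holds on
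the arc $0\le\varphi\le\pi/4$.

Let $A_\delta=c^{-2}A$, for which $|v|=1$ on this arc. Every operator $P$ with
symbol close to $A_\delta$ has only folds, and $P\oplus\Box$ is strictly
hyperbolic. Since $R_1R_2$ has a simple zero in $\vartheta$, the implicit
function theorem gives for such $P$ an arc of parabolic modes, parametrized by
$\varphi\in[0,\pi/4]$ and continuous in $P$, on which \eqref{c13} holds. Let
${\mathcal U}_\delta$ be the open set of these $P$ for which $|v|-1$ takes both
signs on the arc. Each of them has a mode as required.

For small $\tau>0$, the symbol $A_\delta((1+\tau)\xi_1,\xi_2,\xi_3)$ has the
group velocities $((1+\tau)v_1,v_2,v_3)$, whose length is not constant on the
arc. After multiplication by a constant close to $1$, it defines an element of
${\mathcal U}_\delta$. So the operator with symbol $A_\delta$ is in the closure
of ${\mathcal U}_\delta$. Since $A_\delta\to|\xi|^2I$ as $\delta\to0$, the
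union ${\mathcal U}$ of the sets ${\mathcal U}_\delta$ has all the stated
properties.
\end{proof}

\subsection{Perturbation of a circle of tangency}
Resonant operators arise when one perturbs a slowness surface which touches a
plane along a circle, as Fresnel's surface does in Hamilton's conical
refraction. For $|\beta|\le\pi/3$, let
$$
y(\beta)=y_0+\rho_0(\cos2\beta,\sin2\beta),\qquad\xi(\beta)=(y(\beta),1),
$$
where $y_0\in\R^2$ and $\rho_0\ne0$.

\begin{proposition}\label{circle}
Let $A_0$ be the symbol of an operator in ${\mathcal P}_m$. Suppose that $1$ is
a simple eigenvalue of $A_0(\xi(\beta))$, with unit eigenvector $r(\beta)$,
that $r(0)\nparallel r(\pi/4)$, and that for the corresponding branch the
function $\lambda(y,1)-1$ vanishes on the arc $y=y(\beta)$ exactly to second
order. Let $H_0$ be a symmetric matrix of quadratic forms with
\begin{equation}\label{H0}
r(\beta)\cdot H_0(\xi(\beta))r(\beta)
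=\cos^6\beta\,\tan^3\beta\,(\tan\beta-1)^2.
\end{equation}
Then there are $\tau_0>0$ and an open neighborhood ${\mathcal W}$ of $H_0$ such
that the symbols $A_0+\tau H$, $H\in{\mathcal W}$, $0<\tau<\tau_0$, define
resonant operators. They form an open set with $A_0$ in its closure.
\end{proposition}

\begin{proof}
On the arc we have $\nabla\lambda=e_3$, by Euler's identity. Near the arc, the
slowness surface of $A_0+\tau H$ is therefore a graph
$\xi_3=\psi(y;\tau,H)$. At $\tau=0$ the function $\psi-1$ vanishes on the arc
exactly to second order, and $\partial_\tau\psi=-\frac12r\cdot Hr$ there.

Use the coordinates $y=y_0+\rho(\cos2\beta,\sin2\beta)$, and let $q\in\R^2$ be
a bounded parameter. For small $\tau$ and fixed $\beta$, the function
$\psi-\tau q\cdot y$ has a unique critical point in $\rho$ near $\rho_0$, and
it is nondegenerate. The critical value has the form
$1+\tau R(\beta,q;\tau,H)$, with $R$ smooth and
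$$
R(\beta,q;0,H)=-\tfrac12r(\beta)\cdot H(\xi(\beta))r(\beta)-q\cdot y(\beta).
$$
We solve the four equations
\begin{equation}\label{four}
R_\beta(\beta_1)=0,\quad R(\beta_1)-R(\beta_2)=0,\quad
R_{\beta\beta}(\beta_1)=0,\quad R_\beta(\beta_2)=0
\end{equation}
for $(q,\beta_1,\beta_2)$. By \eqref{H0}, $(0,0,\pi/4)$ is a solution when
$(\tau,H)=(0,H_0)$. At this solution the first two expressions have zero
derivatives in $\beta_1,\beta_2$. Their gradients in $q$ are $\rho_0(0,-2)$ and
$\rho_0(-1,1)$, which are independent. The Jacobian of the last two expressions
in $(\beta_1,\beta_2)$ is diagonal, with the nonzero entries
$R_{\beta\beta\beta}(0)$ and $R_{\beta\beta}(\pi/4)$. The implicit function
theorem thus solves \eqref{four} for all $(\tau,H)$ near $(0,H_0)$.

We obtain two critical points of $\psi-\tau q\cdot y$ with the same critical
value. The corresponding points $\xi,\eta$ of the slowness surface share a
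tangent plane. That plane is $\{\zeta:v\cdot\zeta=1\}$, so they share the group
velocity $v$. By the third equation in \eqref{four}, the Hessian of $\psi$ is
singular at the first point, which is therefore parabolic. Finally, the two
frequencies and the two eigenvectors are close to their values at $\beta=0$ and
$\beta=\pi/4$, and so they are not parallel.
\end{proof}

\begin{remark}
Conical points, which are common in crystals, force parabolic modes. Suppose
that $\lambda(\xi)=\min_{|u|=1}(u\cdot A(\xi)u)^{1/2}$ is a simple branch
outside a finite nonempty set of lines through $0$, and is not differentiable
on these lines. As a minimum of smooth functions, $\lambda$ is differentiable
at every $\xi\ne0$ where a smooth function touches it from below. Hence a
minimum point of $\lambda(\xi)/|\xi|$ is off the lines, and $\nabla^2\lambda$
is positive definite on $\xi^\perp$ there. If there were no parabolic mode,
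this would persist on the connected complement of the lines. Then $\lambda$
would be convex, and so touched from below at every point, a contradiction.
\end{remark}

\section{Proof of Theorems \ref{thm1}--\ref{thm3}}\label{sec123}

\subsection{Proof of Theorem \ref{thm2}}
For the equation \eqref{linear}, the gain \eqref{gain} is
$$
\Gamma(t)=\frac1{2Y_0}\int_0^t
(\eta_k\partial_j\phi_l-\eta_j\partial_k\phi_l)(\tau,\tau v)d\tau.
$$
By \eqref{coupling}, Proposition \ref{ray} applies to this integral. We
normalize the resulting free wave $\phi_*$ so that its data have norm $1$ in
$\|\cdot\|_s$.

(i) Suppose $T\ge1$ and $T_s(\ep)>T+1$. Take $\phi=\pm\ep\phi_*$, and let
$t_1$ be a point where $|\Gamma|$ attains its maximum on $[0,T]$. We choose the
sign so that $\Gamma(t_1)>0$. Then
\begin{equation}\label{record}
\Gamma(t_1)=\max_{0\le t\le T}|\Gamma(t)|\ge c\ep T^\gamma.
\end{equation}
Let $h$ be real with $\|h\|_s=\ep$, and let $z$ solve \eqref{linear} with data
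$(0,h)$. We claim that
\begin{equation}\label{claim}
\int_0^T\!\!\int|z|\,dxdt\le CT^{n+2}.
\end{equation}
For \eqref{A}, give $w$ the data $(0,h)$. The solution exists on $[0,T]$, so
$z<1$ there, and \eqref{claim} follows from \eqref{L1}.

For \eqref{B}, give $w$ zero data and put $I(t)=\int\partial_tw_1dx$. Then
$I(0)=0$ and $I'=\int(|\partial z|^4+|\partial w|^4)dx$. With
$\kappa(t)=\min\{1,T+1-t\}$, integration by parts and Young's inequality give
\begin{align*}
\int_0^{T+1}\!\!\int\kappa^4(|\partial z|^4+|\partial w|^4)dxdt
&=4\int_T^{T+1}\kappa^3I\,dt\\
&\le\int_T^{T+1}\!\!\int\kappa^4|\partial w|^4dxdt+CT^n.
\end{align*}
Hence $\int_0^T\!\int|\partial z|^4\le CT^n$. By the support property,
$\int_0^T\!\int|\partial_tz|\le CT^{n+1}$, and \eqref{claim} follows again.

By \eqref{record}, \eqref{claim} and linearity, Proposition \ref{amp} applies
on $[0,t_1]$ with $D=1$ and $\Lambda=CT^{n+2}/\ep$. We obtain
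$\ep T^\gamma\le C\log(T/\ep)$, and therefore
$\ep T^\gamma\le C\log\ep^{-1}$. This proves (i).

(ii) Let $z^+,z^-$ be the functions which Lemma \ref{nirenberg} attaches to the
two scalar unknowns. Let ${\mathcal O}$ be the set of data for which $z^+$ or
$z^-$ exceeds $1$ somewhere. These data have finite lifespan, and
${\mathcal O}$ is open by the energy estimate and the Sobolev inequality.

Suppose that a closed ball with center $d_0$ and radius $\ep$ misses
${\mathcal O}$. Let $\phi_0$ be the free wave of $d_0$, and let $T\ge1$. For
one of the waves $\phi_0\pm\ep\phi_*$ we have
$\max_{[0,T]}|\Gamma|\ge c\ep T^\gamma$. The two scalar equations have opposite
gains, so \eqref{record} holds for one of them. Adding $e^{w(0)}h$ to the
initial velocity of its unknown $w$ changes $z$ by the solution of the linear
equation with data $(0,h)$. If $\|h\|_s$ is a sufficiently small constant,
\eqref{L1} holds both before and after this change. Thus \eqref{hyp1} holds
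with $\Lambda=CT^{n+1}$, where $C$ depends on $d_0$ and $\ep$ but not on $T$.
Proposition \ref{amp} gives $T^\gamma\le C\log(2T)$ for all $T\ge1$, which is
false. So ${\mathcal O}$ is dense. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm1}}
Let ${\mathcal U}$ be the set of Proposition \ref{setU}. The upper bound
follows from Lemma \ref{parabolic} and Theorem \ref{thm2}, with
$\tilde P=\Box$ and $\eta=v$. For the lower bound let $\|d\|_5\le\ep$, and let
$z$ be as in Lemma \ref{nirenberg}. Lemma \ref{decay} gives
$\|\nabla u_1(t)\|_{W^{1,\infty}}\le C\ep(1+t)^{-5/6}$. By the energy estimate
for \eqref{linear} and Gronwall's inequality,
$$
\|z(t)\|_{L^\infty}\le C\|\nabla z(t)\|_{H^1}
\le C\ep\exp\bigl(C\ep(1+t)^{1/6}\bigr).
$$
For small $\ep$ this is less than $1$ as long as
$C\ep(1+t)^{1/6}\le\frac12\log\ep^{-1}$. The lower bound and the last assertion
of the theorem now follow from Lemma \ref{nirenberg}. \hfill$\Box$

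\subsection{Proof of Theorem \ref{thm3}}
Suppose that $(\xi,r,v)$ is a parabolic mode. Choose $\eta\nparallel\xi$ with
$v\cdot\eta=1$, and put
$$
\tilde A(\zeta)=(v\cdot\zeta)^2+|\zeta-(v\cdot\zeta)\eta|^2.
$$
This form is positive definite, and $(\eta,1,v)$ is a mode of $\tilde P$. We
can choose $j,k,l$ satisfying \eqref{coupling}. Then (b) fails, by
Theorem \ref{thm2}.

Conversely, assume (a) and let $\|d\|_7\le\ep$. Put
$S=t\partial_t+x\cdot\nabla$. Both $\phi$ and $S\phi$ are free waves, so
Lemma \ref{decay} gives
$$
\|\nabla\phi(t)\|_{W^{2,\infty}}+\|\nabla S\phi(t)\|_{W^{2,\infty}}
\le C\ep(1+t)^{-1}.
$$
After a linear change of $x$, the equation \eqref{linear} reads
$\Box z=b(\nabla\phi,\nabla z)$ with a bilinear form $b$, and
$\Box Sz=b(\nabla S\phi,\nabla z)+b(\nabla\phi,\nabla Sz)$. The energy estimate
yields
\begin{equation}\label{energy}
E(t):=\|\partial z\|_{H^2}+\|\partial Sz\|_{H^2}+t\|\Box z\|_{H^2}
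\le C\ep(1+t)^{C\ep}.
\end{equation}

We next prove
\begin{equation}\label{half}
\|\nabla z(t)\|_{L^\infty}\le C(1+t)^{-1/2}E(t),
\end{equation}
a version of an estimate of Klainerman and Wang \cite{KW}. Let
$U=(\partial_t+i\sqrt{-\Delta})z$ and, for fixed $t$, let
$a(\zeta)=e^{-it|\zeta|}\hat U(t,\zeta)$. We have
$(\partial_t-i\sqrt{-\Delta})U=\Box z$ and
$SU=(\partial_t+i\sqrt{-\Delta})(S-1)z$. It follows that
$$
\zeta\cdot\nabla a=e^{-it|\zeta|}(t\Box z-SU-3U)^\wedge,
$$
and so the $L^2$ norms of $\langle\zeta\rangle^2a$ and
$\langle\zeta\rangle^2\zeta\cdot\nabla a$ are at most $CE(t)$. As $z$ is real,
$\nabla z$ is the imaginary part of $\nabla(-\Delta)^{-1/2}U$. Hence
$$
|\nabla z(t,x)|\le C\int_{S^2}
\Bigl|\int_0^\infty e^{i\rho(t+x\cdot\omega)}a(\rho\omega)\rho^2d\rho\Bigr|
d\omega.
$$
By one integration by parts and the Schwarz inequality, the inner integral is
at most
$$
C\langle t+x\cdot\omega\rangle^{-1}
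\Bigl(\int_0^\infty\langle\rho\rangle^4
\bigl(|a|^2+|\rho\partial_\rho a|^2\bigr)\rho^2d\rho\Bigr)^{1/2}.
$$
Considering $|x|\le(1+t)/2$ and $|x|>(1+t)/2$ separately, we see that
$\int_{S^2}\langle t+x\cdot\omega\rangle^{-2}d\omega\le C(1+t)^{-1}$. The
Schwarz inequality in $\omega$ now gives \eqref{half}.

Finally, by the Gagliardo--Nirenberg and Sobolev inequalities, \eqref{energy}
and \eqref{half},
$$
\|z\|_{L^\infty}\le C\|z\|_{L^6}^{2/3}\|\nabla z\|_{L^\infty}^{1/3}
\le C\ep(1+t)^{C\ep-1/6}.
$$
For small $\ep$ this is less than $1$ for all $t$, and Lemma \ref{nirenberg}
gives (b). \hfill$\Box$

\section{Proof of Theorems \ref{thm4} and \ref{thm5}}\label{sec45}

\subsection{Proof of Theorem \ref{thm4}}
The amplifying wave now solves a nonlinear equation, and we have no
description of it near the caustic. Holomorphic dependence on the data takes
the place of such a description.

Put $T=\ep^{-(1/\gamma)-\nu}$ and suppose that the conclusion fails for a small
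$\ep$. By the continuation criterion, the solution $u[d]$ then exists on
$[0,T]$ for all complex data with $\|d\|_s\le\ep$, and
\begin{equation}\label{assume}
|\partial u[d]|\le\ep^{-K}\quad\mbox{on }[0,T]\times\R^n.
\end{equation}
If $d$ depends holomorphically on finitely many parameters, so does $u[d]$.
Indeed, its antiholomorphic derivatives solve a linear homogeneous system with
zero data. Constants below are independent of $\ep$.

Define $b^\alpha$ by
$$
b^\alpha\cdot\partial_\alpha\phi
=\frac1{2Y_0}\tilde r\cdot F''(0)[\partial\phi,Y\otimes\tilde r].
$$
By \eqref{second}, Proposition \ref{ray} gives a free wave $\phi_*$, whose data
$d_*$ we normalize by $\|d_*\|_s=1$. For complex $\mu$ with $|\mu|\le\ep/2$,
put $u_\mu=u[\mu d_*]$ and consider the linearized equation
\begin{equation}\label{linearized}
Pz=F'(\partial u_\mu)[\partial z]=:V_\mu^\alpha\partial_\alpha z.
\end{equation}

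{\it Step 1. For every $\ell$ there is $C_\ell$ such that \eqref{linearized}
satisfies all hypotheses of Proposition \ref{amp}, except possibly
\eqref{hyp2}, with $\Lambda=\ep^{-C_\ell}$.}

The solution of \eqref{linearized} with data $(0,h)$ is the derivative of
$u[\mu d_*+q(0,h)]$ in $q\in{\mathbb C}$ at $q=0$. Cauchy's inequality and
\eqref{assume} give $|\partial z|\le2\ep^{-K-1}\|h\|_s$. This implies
\eqref{hyp1}.

To bound the coefficients, let
$d_y=\sum_{|a|\le\ell}y^a\partial_x^ad_*/a!$. The data $\mu d_y$ and
$\mu d_*(\cdot+y)$ have the same derivatives in $y$ of order $\le\ell$ at
$y=0$. So do their solutions, since these derivatives solve the same linear
Cauchy problems. By translation invariance,
$$
\partial_x^a\partial u_\mu=\partial_y^a\,\partial u[\mu d_y]\big|_{y=0},
\quad|a|\le\ell.
$$
We have $\|d_y\|_s<2$ for $y$ in a complex neighborhood of $0$ which is
independent of $\ep$. Cauchy's inequality therefore gives
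$|\partial_x^a\partial u_\mu|\le C\ep^{-K}$. Derivatives in $t$ are then bounded
by powers of $\ep^{-1}$ by means of \eqref{eq}. This completes Step 1.

{\it Step 2. Choice of $\mu$ and of the final time.}
The gain $\Gamma(t,\mu)$ of \eqref{linearized} is holomorphic in $\mu$, with
$$
\Gamma(t,0)=0,\qquad\partial_\mu\Gamma(t,0)
=\int_0^tb^\alpha\cdot(\partial_\alpha\phi_*)(\tau,\tau v)d\tau.
$$
Let ${\mathcal M}(\rho)$ be the maximum of $|\Gamma(t,\mu)|$ over
$0\le t\le T$ and $|\mu|\le\rho$. By Cauchy's inequality, \eqref{raybound} and
\eqref{assume},
$$
c\rho T^\gamma\le{\mathcal M}(\rho)\le\ep^{-K_1},\quad0<\rho\le\ep/2,
$$
where $K_1$ depends only on $K$, $\gamma$, $\nu$ and the degree of $F$. Let
$j_0$ be the integer part of $(\gamma\nu/2)\log_2\ep^{-1}$, and put
$\rho_j=2^{-j-1}\ep$. For small $\ep$ we have
${\mathcal M}(\rho_{j_0})\ge c\ep^{-\gamma\nu/2}\ge1$. The product of the $j_0$
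ratios ${\mathcal M}(\rho_{j-1})/{\mathcal M}(\rho_j)$ is thus at most
$\ep^{-K_1}$. Hence, for some $\rho=\rho_j$ with $1\le j\le j_0$,
$$
{\mathcal M}(2\rho)\le D_0{\mathcal M}(\rho),\qquad
D_0:=2^{4K_1/(\gamma\nu)}.
$$
The Borel--Carath\'eodory inequality states that a holomorphic function $G$
with $G(0)=0$ satisfies
$\max_{|\mu|\le\rho}|G|\le2\max_{|\mu|\le2\rho}\re G$. So there are $t_1\le T$
and $|\mu_1|\le2\rho$ with
\begin{equation}\label{large}
\re\Gamma(t_1,\mu_1)\ge\tfrac12{\mathcal M}(\rho)\ge c\ep^{-\gamma\nu/2}.
\end{equation}
For $t\le t_1$ we then have
$|\Gamma(t,\mu_1)|\le{\mathcal M}(2\rho)\le2D_0\re\Gamma(t_1,\mu_1)$.

Now apply Proposition \ref{amp} on $[0,t_1]$ with $D=2D_0$, which fixes $\ell$
independently of $\ep$. By Step 1 we get
$\re\Gamma(t_1,\mu_1)\le C\log\ep^{-1}$. For small $\ep$ this contradicts
\eqref{large}. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm5}}
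In each case we construct symbols $A_0$ which satisfy the hypotheses of
Proposition \ref{circle} and tend to the given symbol as $\delta\to0$. We use
the following observation. With $x=\tan\beta$, the four functions
\begin{equation}\label{span}
\cos\beta,\quad\sin\beta,\quad\cos\beta\cos2\beta,\quad\cos\beta\sin2\beta
\end{equation}
are $\cos^3\beta$ times $1+x^2$, $x+x^3$, $1-x^2$ and $2x$. Their span contains
$x^3\cos^3\beta$ and $(x-1)^2\cos^3\beta$. The right-hand side of \eqref{H0} is
therefore a quadratic form in the functions \eqref{span}.

(i) By reordering and scaling we may assume $c_1=c_2=1$. Let $A_0$ be the
direct sum of the $2\times2$ symbol of Remark \ref{explicit} and the symbols
$c_j^2|\xi|^2$, $j\ge3$. Take
$$
y(\beta)=-\delta(\cos2\beta,\sin2\beta),\qquad
r(\beta)=(\cos\beta,\sin\beta,0,\dots,0).
$$
The corresponding branch is given by $\lambda(y,1)^2=1+(|y|-\delta)^2$. It is
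simple on the arc for small $\delta>0$, because the other eigenvalues there are
$1+4\delta^2$ and $c_j^2(1+\delta^2)$. The entries $r_1\xi_3$, $r_2\xi_3$,
$r_1\xi_1$, $r_1\xi_2$ of $r\otimes\xi$ are nonzero constant multiples of the
functions \eqref{span}. So \eqref{H0} holds with $u\cdot H_0(\xi)u$ a suitable
quadratic form in $u\otimes\xi$, and Proposition \ref{circle} gives (i).

(ii) After scaling, the isotropic symbol is
$c^2(u\cdot\xi)^2+|\xi\times u|^2$ with $c>1$. We use one of the elastic media
of Green \cite{G}, whose shear waves obey Fresnel's law. With
$\omega=e_3+\delta e_1$, put
$$
u\cdot A_0(\xi)u=c^2(u\cdot\xi)^2+|e_3\times(\xi\times u)|^2
+(\omega\cdot(\xi\times u))^2.
$$
For $E=(u\otimes\xi+\xi\otimes u)/2$ we have
$$
u\cdot\xi=\operatorname{tr}E,\qquad
(\xi\times u)\otimes(\xi\times u)=-4\operatorname{cof}E.
$$
Hence $A_0$ comes from a stiffness which tends to the isotropic one as
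$\delta\to0$.

The vector $\xi$ is an eigenvector of $A_0(\xi)$ with eigenvalue $c^2|\xi|^2$.
For $u\perp\xi$,
$$
u\cdot A_0(\xi)u-\xi_3^2|u|^2=|\xi|^2u_3^2+(u\cdot(\omega\times\xi))^2.
$$
The determinant of this form on $\xi^\perp$ is the square of
$$
\xi\cdot\bigl(e_3\times(\omega\times\xi)\bigr)
=\delta\xi_1\xi_3-\xi_1^2-\xi_2^2.
$$
For $\xi_3=1$ the last expression vanishes simply on the arc
$$
y(\beta)=\tfrac\delta2(1,0)+\tfrac\delta2(\cos2\beta,\sin2\beta).
$$
The form is nonzero there, because $y(\beta)\ne0$. Thus $1$ is a simple
eigenvalue on the arc, with $r(\beta)=(-\sin\beta,\cos\beta,0)$, and
$\lambda(y,1)-1$ vanishes exactly to second order.

For $u=r(\beta)$ and $\xi=\xi(\beta)$, the entries $E_{23}$, $E_{13}$,
$E_{12}$, $E_{22}$ are nonzero constant multiples of the functions
\eqref{span}. So \eqref{H0} holds with $u\cdot H_0(\xi)u$ a quadratic form in
$E$. Letting $H$ in Proposition \ref{circle} range over the symbols of all
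nearby quadratic forms in $E$, we obtain an open set of stiffnesses with
resonant operators, whose closure contains the stiffness of $A_0$. The union of
these sets over small $\delta$ proves (ii). \hfill$\Box$

\end{document}
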